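\documentclass[10pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{The Frankl--Kupavskii conjecture on the Erd\H{o}s--Kleitman matching problem with an absolute threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
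Let $e(n,s)$ denote the largest size of a family of subsets of $[n]$ without $s$ pairwise disjoint members, and write $n=(m+1)s-\ell$.
A conjecture of Frankl and Kupavskii states that for $1\le\ell\le\lceil s/2\rceil$ this size is attained by
\[
P(m,s,\ell;L)\coloneqq\{A\subseteq[n]:|A|+|A\cap L|\ge m+1\},\qquad |L|=\ell-1.
\]
It is known when $s$ is large in terms of $m$.
We prove it for all $m$ once $s$ exceeds an absolute constant.
More generally, we determine $e(n,s)$ and all extremal families for $m\ge3$, $\ell\le(1-\eps)s$ and $s\ge s_0(\eps)$.
The same argument gives the Erd\H{o}s Matching Conjecture for $k$-uniform families with no $t$-matching whenever $n\ge(1+\eps)kt$ and $t\ge t_0(\eps)$, with $t_0$ independent of $k$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Write $[n]\coloneqq\{1,\ldots,n\}$, and let $\binom Xk$ and $\binom X{\ge k}$ consist of the subsets of $X$ of size $k$ and of size at least $k$.
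An \emph{$s$-matching} in a family $\F$ consists of $s$ pairwise disjoint members, and $\nu(\F)$ is the largest $s$ for which one exists.

Let $e_k(n,t)$ be the largest size of a family $\G\subseteq\binom{[n]}k$ with $\nu(\G)<t$.
According to the Erd\H{o}s Matching Conjecture \cite{Erdos}, for $n\ge kt$,
\begin{equation}\label{eq:EMC}
e_k(n,t)=\max\left\{\binom nk-\binom{n-t+1}k,\ \binom{kt-1}k\right\}.
\end{equation}
This is true for $k=2$ \cite{EG} and $k=3$ \cite{FranklDAM}.
Frankl \cite{Frankl2013} proved it for $n\ge(2k-1)t$, and Frankl and Kupavskii \cite{FK2022} for $n\ge\frac{5k-2}3t$ when $t$ exceeds an absolute constant.
More is known when $t$ is large in terms of $k$.
Cao, Liu and Zhang \cite{CLZ} reached $n\ge(k+1)t$, and the whole range of $n$ was then covered.\footnote{A proof of the full conjecture is claimed in \cite{Mishra}. The later papers \cite{CLZ,CSW} treat the conjecture as open, and we do not use that claim.}

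\begin{theorem}[Chi, Sun and Wang \cite{CSW}]\label{thm:CSW}
For every $k\ge3$, formula \eqref{eq:EMC} holds for all $t\ge t_0(k)$ and $n\ge kt$.
\end{theorem}

The Erd\H{o}s--Kleitman problem is the non-uniform version of this question.
It asks for
\[
e(n,s)\coloneqq\max\{|\F|:\F\subseteq2^{[n]},\ \nu(\F)<s\}.
\]
Kleitman \cite{Kleitman} solved it for $n\equiv0,-1\pmod s$.
Write $n=(m+1)s-\ell$ with $1\le\ell\le s$.
For $L\in\binom{[n]}{\ell-1}$ and $L'\in\binom{[n]}{m\ell-1}$, put
\begin{align*}
P(m,s,\ell;L)&\coloneqq\{A\subseteq[n]:|A|+|A\cap L|\ge m+1\},\\
P'(m,s,\ell;L')&\coloneqq\binom{L'}m\cup\binom{[n]}{\ge m+1},
\end{align*}
and denote their sizes by $|P(m,s,\ell)|$ and $|P'(m,s,\ell)|$.
The first family has no $s$-matching because $n+|L|<(m+1)s$.
The second has none because an $s$-matching would need $\ell$ disjoint $m$-sets inside $L'$.

\begin{conjecture}[Frankl and Kupavskii \cite{FK2017}]\label{conj}
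If $s\ge2$, $m\ge1$ and $1\le\ell\le\lceil s/2\rceil$, then $e((m+1)s-\ell,s)=|P(m,s,\ell)|$.
\end{conjecture}

Frankl and Kupavskii \cite{FK2017} verified this for $m=1$, for $\ell=2$ and $s\ge5$, and for $s\ge(m+3)\ell+3$.
Kupavskii and Sokolov settled $m=2$ \cite{KS2025}, and also $\ell\le(1/2-\eps)s$ for $s\ge s_0(m,\eps)$ \cite{KSMore}.
Independently, Chi and Wang went beyond the conjectured range.

\begin{theorem}[Chi and Wang \cite{CW}]\label{thm:CW}
Let $m\ge3$, $\eps>0$ and $s\ge s_0(m,\eps)$.
If $1\le\ell\le(\frac{m+1}{2m+1}-\eps)s$, then $e((m+1)s-\ell,s)=|P(m,s,\ell)|$, and the extremal families are the families $P(m,s,\ell;L)$.
\end{theorem}

Very recently, Chi, Kupavskii, Sokolov and Wang \cite{CKSW} determined $e((m+1)s-\ell,s)$ for all $\ell$, again for $s\ge s_0(m)$.
The part of their result relevant here is the following.

\begin{theorem}[{\cite[Theorem 2.3]{CKSW}}]\label{thm:CKSW}
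Let $m\ge3$, $\eps>0$ and $s\ge s_0(m,\eps)$.
If $1\le\ell\le(1-\eps)s$, then
\[
e((m+1)s-\ell,s)=\max\{|P(m,s,\ell)|,|P'(m,s,\ell)|\}.
\]
The extremal families are those of the form $P(m,s,\ell;L)$ or $P'(m,s,\ell;L')$ that attain this maximum.
\end{theorem}

For $\ell\ge3$, each of these results covers only finitely many $m$ for a given $s$.
As far as we know, there was no pair $(s,\ell)$ with $\ell\ge3$ for which Conjecture~\ref{conj} had been proved for all $m$.
Our main theorem imposes no relation between $m$ and $s$.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $N_0=N_0(\eps)$ with the following property.
Let $m,s\ge N_0$, $1\le\ell\le(1-\eps)s$ and $n=(m+1)s-\ell$.
Then every $\F\subseteq2^{[n]}$ with $\nu(\F)<s$ satisfies $|\F|\le|P(m,s,\ell)|$, with equality exactly when $\F=P(m,s,\ell;L)$ for some $L\in\binom{[n]}{\ell-1}$.
\end{theorem}

The earlier theorems take care of the finitely many $m<N_0$.

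\begin{corollary}\label{cor:uniform}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is an absolute constant $s_0$ such that Conjecture~\ref{conj} holds for all $s\ge s_0$ and all $m\ge1$. In particular, it holds whenever $s\ge s_0\ell$.
\item Theorem~\ref{thm:CKSW} holds with a threshold $s_0(\eps)$ that does not depend on $m$.
\end{enumerate}
\end{corollary}

The proof also applies to the uniform problem, where it lowers the constant $5/3$ of \cite{FK2022} to $1+\eps$.

\begin{theorem}\label{thm:emc}
For every $\eps>0$ there is $t_0=t_0(\eps)$ such that \eqref{eq:EMC} holds for all $k\ge2$, $t\ge t_0$ and $n\ge(1+\eps)kt$.
If also $k\ge t_0$, then every extremal family consists of all $k$-sets meeting a fixed $(t-1)$-set.
\end{theorem}

The factor $1-\eps$ in Theorem~\ref{thm:main} cannot be replaced by $1$, since $P(m,s,\ell;L)$ is not extremal when $m$ is fixed and $s-\ell=o(s)$ \cite{CKSW}.
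We do not prove Conjecture~\ref{conj} in full.
It remains open for finitely many values of $s$, and we have not computed $s_0$.

The main new step is to cut the ground set at random into cells of size about $m/d$, for a constant $d$.
Unions of cells form a hypergraph of bounded uniformity, and we show that its degrees are controlled by the vertex degrees of $\F$, however large $m$ is.
The rest builds on earlier ideas.
The passage from fractional covers to tail probabilities is due to Alon et al.\ \cite{AFHRS}, and Claim~\ref{cl:cover} is a version for unbounded uniformity of the approximate-cover lemma in \cite{CLZ}.
The tail bound rests on a theorem of Vlassis and Thomas \cite{VT}, whose use for Feige-type inequalities comes from \cite{FHWYZZ,NW}; we need a strict form.
Averaging over random disjoint blocks follows \cite{Kleitman,Frankl2013,FK2017}, and completing a matching of small sets by $(m+1)$-sets follows \cite{CW,KSMore}.

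Section~\ref{sec:lems} contains the general tools.
Section~\ref{sec:setup} states a common generalization of the two theorems and introduces the random cells, and Section~\ref{sec:proof} proves that generalization.
The results above are deduced in Section~\ref{sec:deduce}.
One analytic estimate is postponed to Appendix~\ref{app}.

\section{Definitions and lemmas}\label{sec:lems}

We write $x_+=\max\{x,0\}$ and $w(A)=\sum_{v\in A}w(v)$.
The \emph{density} of a family in $\binom Xk$ is the proportion of $k$-subsets of $X$ that belong to it.
Random choices are uniform unless stated otherwise, and $E_0,E_1,\ldots$ are independent exponential random variables of mean $1$.
A \emph{fractional matching} gives nonnegative weights to the edges of a hypergraph so that the total weight at each vertex is at most $1$.

We start with three known results.

\begin{theorem}[Kahn \cite{Kahn}]\label{thm:kahn}
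For all $k$ and $\zeta>0$ there is $\sigma>0$ such that the following holds.
Suppose that a $k$-uniform hypergraph $H$ has a fractional matching of total weight $W$ in which the edges through any two vertices have total weight less than $\sigma$.
Then $\nu(H)\ge(1-\zeta)W$.
\end{theorem}

\begin{theorem}[Vlassis and Thomas \cite{VT}]\label{thm:VT}
For $x\in[0,\infty)^m$, let
\[
\Psi(x)=\Prob(x_1E_1+\cdots+x_mE_m\le E_0+E_1+\cdots+E_m).
\]
If $X_1,\ldots,X_m$ are independent, nonnegative and have means at most $1$, then $\Prob(\Psi(X_1,\ldots,X_m)\le a)\le a$ for all $a\in[0,1]$.
\end{theorem}

The next bound is Bennett's moment estimate \cite{Bennett}, which holds without replacement by \cite[Theorem 4]{Hoeffding}.

\begin{lemma}\label{lem:bennett}
Let $b>0$, and let $(b_v)_{v\in V}$ be real numbers with sum $0$ and $b_v\le b$.
Let $Q$ be a random $h$-subset of $V$, and suppose that $\frac h{|V|}\sum_vb_v^2\le\sigma^2$.
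Then for every $\theta>0$,
\[
\E\exp\Bigl(\theta\sum_{v\in Q}b_v\Bigr)\le\exp\bigl(\sigma^2e^{\theta b}/b^2\bigr).
\]
\end{lemma}

For $f\colon\binom Vk\to\mathbb R$ and an $h$-set $Q\subseteq V$, let $f^{(h)}(Q)$ be the average of $f$ over the $k$-sets containing $Q$.
The following facts about the Johnson scheme are standard.

\begin{lemma}\label{lem:slice}
Let $|V|=N\ge2k$ and $f\colon\binom Vk\to\mathbb R$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $A,A'$ are random disjoint $k$-sets, then $|\Cov(f(A),f(A'))|\le\frac k{N-k}\Var f$.
\item We have $\Var f^{(1)}\le\frac1k\Var f$, and for $1\le h\le k$,
\[
f^{(h)}(Q)=\E f+\frac{N-1}{N-h}\sum_{v\in Q}\bigl(f^{(1)}(v)-\E f\bigr)+g(Q),
\]
where $\E g^2\le(h/k)^2\Var f$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions on $\binom Vk$ form an orthogonal sum of non-isomorphic irreducible modules $W_0,\ldots,W_k$ of the symmetric group.
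Here $W_j$ is spanned by the functions $\chi(A)=\prod_{i=1}^j(\one_{u_i\in A}-\one_{u_i'\in A})$, with all $u_i,u_i'$ distinct; see \cite{Filmus}.
Write $(x)_j=x(x-1)\cdots(x-j+1)$.
Directly from the definition,
\[
\E[\chi(A')\mid A]=(-1)^j\frac{(k)_j}{(N-k)_j}\chi(A),\qquad
\chi^{(h)}(Q)=\frac{(N-k)_j}{(N-h)_j}\chi(Q).
\]
The first identity gives (i).
Since $\E\chi^2=2^j(k)_j(N-k)_j/(N)_{2j}$, the second identity and Schur's lemma show that $f\mapsto f^{(h)}$ multiplies squared norms on $W_j$ by
\[
\frac{(h)_j(N-k)_j}{(k)_j(N-h)_j}\le(h/k)^j.
\]
The images of different $W_j$ are orthogonal.
The components in $W_0$ and $W_1$ give the first two terms in (ii), and the remaining components give $g$.
\end{proof}

Our next lemma bounds the density of a partite hypergraph with small matching number.
In a $k$-partite $k$-uniform hypergraph $H$, a \emph{transversal} is a choice of one vertex from each part.
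Let $\pi(H)$ be the proportion of transversals that are edges, and $\pi(Q)$ the proportion that are edges containing the vertex $Q$.

\begin{lemma}\label{lem:sparse}
Suppose that each part of $H$ has at least $p$ vertices, that $\nu(H)\le r$, and that $k^2(r+1)<tp^2$.
Then $\pi(H)\le rt+\sum_Q(\pi(Q)-t)_+$.
\end{lemma}

\begin{proof}
Call $Q$ \emph{large} if $\pi(Q)\ge t/k$.
Let $j$ be the number of large vertices, and let $\mathcal M$ be a maximum matching among the edges with no large vertex.

Two given vertices lie in at most a $p^{-2}$ proportion of the transversals.
Hence a large vertex lies in an edge avoiding any $k(r+1)$ other vertices.
If $|\mathcal M|+j>r$, we could choose $r+1-|\mathcal M|$ large vertices and greedily extend $\mathcal M$ by one edge through each of them.
Thus $|\mathcal M|+j\le r$.
Every edge contains a large vertex or a vertex of $\mathcal M$, so
\[
\pi(H)\le\sum_{Q\text{ large}}\pi(Q)+|\mathcal M|t\le rt+\sum_Q(\pi(Q)-t)_+.\qedhere
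\]
\end{proof}

We finish with a strict tail bound for weights that stay away from $1$.
It relies on the following estimate, proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:exp}
There are absolute constants $\tau_0,C>0$ such that the following holds for $0<\tau\le\tau_0$ and $\tau^{2/3}\le\mu\le1$.
If $x_1,\ldots,x_m\in[0,1-\tau]$ have sum $1$, then
\[
\Prob\Bigl(\sum_ix_iE_i>\mu\Bigr)\ge\psi(\mu,\tau)\coloneqq\exp\bigl(-\mu+(1-\mu)\tau-C\tau^{4/3}\bigr).
\]
\end{lemma}

\begin{lemma}\label{lem:tail}
Fix $0<\tau\le\tau_0$ and $\tau^{2/3}\le\mu<1$.
Let $m\to\infty$ and $|V|/m\to\infty$, and let $A$ be a random $m$-subset of $V$.
If $w\colon V\to[0,1-\tau]$ satisfies $\E w(A)\le\mu+o(1)$, then $\Prob(w(A)<1)\ge\psi(\mu,\tau)-o(1)$.
\end{lemma}

\begin{proof}
Choose $v_1,\ldots,v_m\in V$ independently, and put $S=\sum_iw(v_i)$.
Obtain $A$ from $\{v_1,\ldots,v_m\}$ by adding random new elements.
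The expected number of new elements is at most $m^2/|V|$, and each has conditional expected weight at most $w(V)/(|V|-m)=O(1/m)$.
Hence $\E(w(A)-S)_+=o(1)$.
We may therefore choose a positive $\omega=o(1)$ such that
\begin{gather*}
\E S\le\mu+\omega,\qquad \Prob(w(A)\ge1)\le\Prob(S\ge1-\omega)+o(1),\\
\Prob\bigl(E_0+\cdots+E_m>(1+\omega)m\bigr)=o(1).
\end{gather*}

Put $X_i=mw(v_i)/(\mu+\omega)$, and fix an outcome with $S\ge1-\omega$.
The numbers $x_i=w(v_i)/S$ have sum $1$ and are at most $(1-\tau)/(1-\omega)$.
By Lemma~\ref{lem:exp} and the continuity of $\psi$,
\[
\Psi(X_1,\ldots,X_m)\le\Prob\Bigl(\sum_ix_iE_i\le\frac{(\mu+\omega)(1+\omega)}{1-\omega}\Bigr)+o(1)\le1-\psi(\mu,\tau)+o(1),
\]
uniformly over such outcomes.
Theorem~\ref{thm:VT} now gives $\Prob(S\ge1-\omega)\le1-\psi(\mu,\tau)+o(1)$.
\end{proof}

\section{Comparison setup}\label{sec:setup}

To treat the uniform and non-uniform problems together, we allow a few spare elements and the omission of the lower layers.
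Put $n_0\coloneqq(m+1)s-\ell$, and call a matching \emph{short} if its union has at most $n_0$ elements.
Let $\U$ be either $2^{[n]}$ or $\binom{[n]}{\ge m}$.
For $L\subseteq[n]$, put
\[
P_L\coloneqq\{A\in\U:|A|+|A\cap L|\ge m+1\}.
\]

\begin{theorem}\label{thm:general}
For every $0<\eps<1/2$ there is $N_0$ such that the following holds for $m,s\ge N_0$, $1\le\ell\le(1-\eps)s$ and $n_0\le n\le n_0+m$.
If $\F\subseteq\U$ has no short $s$-matching and $|\F|\ge|P_{[\ell-1]}|$, then $\F=P_L$ for some $L\in\binom{[n]}{\ell-1}$.
\end{theorem}

Suppose that the theorem fails for some $\eps$.
Then there is a sequence of counterexamples $\F$ with $m\to\infty$ and $s\to\infty$, and we may assume that $\ell/s\to\lambda\in[0,1-\eps]$.
Throughout this section and the next, asymptotic notation refers to this sequence, and inequalities are claimed for its sufficiently late terms.
Implicit constants may depend on $\eps$ and on parameters declared to be fixed.
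Put $c\coloneqq s-\ell\ge\eps s$.
A set is \emph{missing} if it is not in $\F$.

We will use the following estimates without comment.
If $X\subseteq[n]$ and $n-|X|=O(s)$, then $|X|=(1+o(1))ms$, and for $|k-m|\le2$,
\[
\binom{|X|}{k+1}=(1+o(1))s\binom{|X|}k,\qquad
\binom{|X|}k=\bigl(e^{-(n-|X|)/s}+o(1)\bigr)\binom nk.
\]
Moreover, $\binom{|X|}k\le\frac2s\binom{|X|}{k+1}$ for every $k<m$.

Given $L\subseteq[n]$ with $|L|\le\ell-1$, put
\[
R\coloneqq[n]\setminus L,\qquad r\coloneqq\ell-1-|L|,\qquad M\coloneqq\binom{|R|}m.
\]
A set has \emph{type} $(a,b)$ if it has $a$ elements in $L$ and $b$ in $R$.
The members of $\U\setminus P_L$ have $2a+b\le m$, and we call such types \emph{low}.
There are at most $(4/s)^a(2/s)^iM$ sets of type $(a,m-2a-i)$.
Consequently,
\begin{equation}\label{eq:types}
\parbox{0.85\textwidth}{the low types other than $(0,m)$ contain $O(M/s)$ sets, and all but $O(M/s^2)$ of these have type $(0,m-1)$ or $(1,m-2)$.}
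\end{equation}
Taking $|L|=\ell-1$ gives $|\U\setminus\F|\le(e^{-\lambda}+o(1))\binom nm$.
Thus the density $y_i$ of missing sets in $\binom{[n]}{m+i}$ satisfies
\begin{equation}\label{eq:y}
y_0\le e^{-\lambda}+o(1),\qquad y_1\le2/s,\qquad y_2\le2/s^2.
\end{equation}

We now introduce the random cells.
Fix $d\ge1$, and write $m-1=h_1+\cdots+h_d$ with the $h_i$ as equal as possible.
Put $z\coloneqq2c+r+1$, so that $2\eps s\le z\le2s$.
A \emph{$d$-board} on $R$ is a uniformly random labelled system of pairwise disjoint subsets of $R$, called \emph{cells}, arranged in $d+1$ parts:
\begin{itemize}
\item the part $V_0$ consists of $z$ singletons;
\item for $1\le i\le d$, the part $V_i$ consists of $s$ cells $Q_{i,1},\ldots,Q_{i,s}$ of size $h_i$.
\end{itemize}
The cells cover $s(m-1)+z=n_0-|L|$ elements, so every matching inside the cells and $L$ is short.

We identify a transversal of $V_0,\ldots,V_d$ with its union, which is a random $m$-subset of $R$.
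Let $H$ be the $(d+1)$-partite hypergraph of transversals that belong to $\F$.
For $f\colon\binom Rm\to\mathbb R$, let $\bar f$ be the average of $f$ over all transversals, and $\deg_f(Q)$ its average over those containing the cell $Q$.
For $i=1,2$, let $Y_i$ be the proportion of missing sets among the unions of one cell from each of $V_1,\ldots,V_d$ and $i+1$ cells from $V_0$.
Then $\E Y_i$ is the density of missing sets in $\binom R{m+i}$.

\begin{lemma}\label{lem:variance}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Take at most $s$ random disjoint $k$-subsets of $R$, where $k\le m$.
The number of them that lie in a given family of density $p$ has variance at most $3sp$.
\item Fix $d$ and $K$, and let $f\colon\binom Rm\to[0,K]$ have mean $\alpha$.
Then $\Var\bar f=O(\alpha/s)$.
If $Q$ is the cell with a given label and $|Q|=h$, then $\E(\deg_f(Q)-f^{(h)}(Q))^2=O(\alpha/s)$.
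\end{enumerate}
\end{lemma}

\begin{proof}
In each application of Lemma~\ref{lem:slice}(i) below, the factor $k/(N-k)$ is at most $2/s$.
So the variance in (i) is at most $sp+s^2(2/s)p$.

For (ii), note that $\Var f\le K\alpha$.
An $O(1/s)$ proportion of the pairs of transversals share a cell, and for these the covariance is at most $\Var f$.
Every other pair is a random pair of disjoint $m$-sets, with covariance at most $(2/s)\Var f$.
This bounds $\Var\bar f$.
For the last assertion, condition on $Q$ and apply the same argument to the function $B\mapsto f(Q\cup B)$ on $\binom{R\setminus Q}{m-h}$.
Its variance, averaged over $Q$, is at most $\Var f$.
\end{proof}

The next lemma is the source of the uniformity in $m$.
It shows that cells rarely have much larger degree than single elements.

\begin{lemma}\label{lem:degree}
For all fixed $0<\zeta<1$ and $K\ge1$ there is $d=d(\zeta,K)$ with the following property.
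Let $f\colon\binom Rm\to[0,K]$ have mean $\alpha$, and suppose that $f^{(1)}(v)\le\beta\le1$ for all $v\in R$.
Then a $d$-board satisfies
\[
\E\Bigl[\sum_{Q\in V_0}(\deg_f(Q)-\alpha-\zeta)_++\sum_{Q\notin V_0}(\deg_f(Q)-\beta-\zeta)_+\Bigr]\le\zeta\alpha s.
\]
\end{lemma}

\begin{proof}
We have $\alpha\le\beta$, and we may assume that $\alpha>0$.
We use the inequality $(x-t)_+\le x^2/(4t)$ for $t>0$.
For $Q\in V_0$, Lemmas~\ref{lem:slice}(ii) and~\ref{lem:variance}(ii) give $\E(\deg_f(Q)-\alpha)^2=O(\alpha/m+\alpha/s)$.
So the first sum has expectation $o(\alpha s)$.

Let $d\ge8K$, and consider a cell $Q\notin V_0$ of size $h\le2m/d$.
By the same two lemmas,
\[
\deg_f(Q)=\alpha+S+g+g',\qquad S=\sum_{v\in Q}b_v,\qquad b_v=(1+o(1))(f^{(1)}(v)-\alpha),
\]
where the factor $1+o(1)$ does not depend on $v$, $\E g^2\le4K\alpha/d^2$ and $\E g'^2=O(\alpha/s)$.
Put $b=\beta-\alpha+\zeta/4\in[\zeta/4,2]$.
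Then $b_v\le b$ for all $v$, and
\[
(\deg_f(Q)-\beta-\zeta)_+\le(S-b-\zeta/4)_++(g^2+g'^2)/\zeta.
\]
By Lemma~\ref{lem:slice}(ii), we may apply Lemma~\ref{lem:bennett} with $\sigma^2=4K\alpha/d\le1/2$.
Choose $\theta$ with $e^{\theta b}=\sigma^{-2}$.
Then $\theta\ge1/3$ and $\E e^{\theta S}\le e^{16/\zeta^2}$.
Since $x_+\le e^{\theta x}/\theta$,
\[
\E(S-b-\zeta/4)_+\le3e^{16/\zeta^2}(\sigma^2)^{1+\zeta/(4b)}\le3e^{16/\zeta^2}\,\frac{4K\alpha}d\Bigl(\frac{4K}d\Bigr)^{\zeta/8}.
\]
There are $ds$ such cells, so the second sum has expectation at most
\[
\Bigl(12Ke^{16/\zeta^2}(4K/d)^{\zeta/8}+\frac{4K}{\zeta d}+o(1)\Bigr)\alpha s.
\]
It remains to choose $d$ large.
\end{proof}

Finally, we show that members of $\F$ outside $P_L$ force members of $P_L$ to be missing.
Let $\rho$ be the density of missing sets in $\binom R{m+1}$.
For $v\in L$, let $\rho_v$ be the proportion of sets $B\in\binom R{m-1}$ for which $B\cup\{v\}$ is missing.
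Put
\[
\kappa\coloneqq s\rho+\frac1s\sum_{v\in L}\rho_v.
\]
Counting the missing sets of types $(0,m+1)$ and $(1,m-1)$ gives
\begin{equation}\label{eq:loss}
|P_L\setminus\F|\ge\kappa M/2.
\end{equation}

\begin{lemma}\label{lem:completion}
Suppose that $r=o(s)$ and that $\rho_v\le\eps/4$ for all $v\in L$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For fixed $d$, a $d$-board satisfies $\Prob(\nu(H)>r)=O(\kappa)$.
\item Let $1\le t\le r+1$, let $S_1,\ldots,S_t\subseteq L$ be disjoint, and let $b_1,\ldots,b_t\ge0$ be integers with $|S_i|+b_i\ge1$ if $t>1$ and
\[
\sum_{i=1}^t(m+1-2|S_i|-b_i)\ge r+1.
\]
If $A_1,\ldots,A_t$ are random disjoint subsets of $R$ of sizes $b_1,\ldots,b_t$, then $\Prob(S_i\cup A_i\in\F\text{ for all }i)=O(\kappa)$, uniformly in these data.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider at most $s$ random disjoint $(m-1)$-subsets of $R$, which we call \emph{blocks}.
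Call the collection \emph{good} if, for each $v\in L$, fewer than $\eps s/2$ blocks $B$ have $B\cup\{v\}$ missing.
By Lemma~\ref{lem:variance}(i) and Chebyshev's inequality, it fails to be good with probability at most
\[
\sum_{v\in L}\frac{3s\rho_v}{(\eps s/4)^2}=O(\kappa).
\]
Recall that $|L|\le(1-\eps)s$.
So, from any $s-o(s)$ blocks of a good collection, we can greedily assign distinct blocks $B$ to the elements $v\in L$ with $B\cup\{v\}\in\F$.

(i) Use the blocks $B_a=\bigcup_{i=1}^dQ_{i,a}$ for $a\in[s]$.
Suppose that they form a good collection and that $H$ has $r+1$ disjoint edges.
These edges meet at most $d(r+1)=o(s)$ blocks, so we can assign untouched blocks to all elements of $L$.
We now have $\ell$ disjoint members of $\F$.
There remain $c$ cells in each of $V_1,\ldots,V_d$, and $2c$ cells in $V_0$.

Group the remaining cells at random into $c$ sets, each with one cell from each of $V_1,\ldots,V_d$ and two from $V_0$.
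The expected number of missing sets among them is at most
\[
cY_1\frac{s^d\binom z2}{c^d\binom{2c}2}\le2\eps^{-d-2}sY_1.
\]
This must be at least $1$, since $\F$ has no short $s$-matching.
As $\E Y_1=\rho$, Markov's inequality shows that this happens with probability $O(s\rho)$.

(ii) Put $L'=L\setminus\bigcup_iS_i$ and $p=s-t-|L'|\ge c$.
We have
\[
\sum_{i=1}^t(|S_i|+b_i)+m|L'|+(m+1)p\le(m+1)s-(r+1)-|L|=n_0.
\]
Hence, disjointly from $A_1,\ldots,A_t$, we can choose in $R$ a random system of $s-t$ disjoint blocks and a further set $Z$ of $2p$ elements.
For a block $B$, let $Y(B)$ be the proportion of pairs in $Z$ whose union with $B$ is missing.
Then $\E\sum_BY(B)\le s\rho$.

Outside an event of probability $O(\kappa)$, the blocks form a good collection and $\sum_BY(B)<1$.
In that case, assign blocks to the elements of $L'$, and distribute $Z$ in random pairs among the other $p$ blocks.
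With positive probability all $s-t$ resulting sets belong to $\F$.
Together with the sets $S_i\cup A_i$ they form a short $s$-matching, so some $S_i\cup A_i$ is missing.
\end{proof}

\section{Proof of Theorem~\ref{thm:general}}\label{sec:proof}

We first locate almost all of the set $L$.
We then distinguish two cases, according to whether it can be extended to $\ell-1$ elements.

\subsection{Stability of the \texorpdfstring{$m$}{m}-th layer}

In this subsection, $A$ is a random $m$-subset of $[n]$.

\begin{claim}\label{cl:cover}
There is $w\colon[n]\to[0,1]$ such that $w([n])\le(\lambda+o(1))s$ and $\Prob(A\in\F,\ w(A)<1)=o(1)$.
\end{claim}

\begin{proof}
Fix $0<\gamma<\eps/4$, and put $K=\gamma^{-2}$ and $\zeta=\gamma/7$.
Consider the linear program that maximizes $\E f$ over functions $f\colon\binom{[n]}m\to[0,K]$ that vanish outside $\F$ and satisfy $f^{(1)}(v)\le1$ for all $v$.
We show that its value is less than $\lambda+3\gamma$.

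Suppose that a feasible $f$ has $\E f\ge\lambda+3\gamma$, and note that $\E f\le1$.
Take $L=\emptyset$ and a $d$-board with $d=d(\zeta,K)$; here $z=2s-\ell\ge s$.
By Lemmas~\ref{lem:variance}(ii) and~\ref{lem:degree}, \eqref{eq:y}, and the inequalities of Markov and Chebyshev, some board satisfies
\[
\bar f\ge\E f-\zeta,\qquad\sum_Q(\deg_f(Q)-1-\zeta)_+\le4\zeta s,\qquad Y_1\le\frac8s,\qquad Y_2\le\frac8{s^2}.
\]

Give each edge $T$ of $H$ the weight $f(T)/(s^{d-1}z)$.
The total weight is $s\bar f$.
The weight at a cell $Q$ is at most $\deg_f(Q)$, and the weight at a pair of cells is at most $K/s$.
Go through the cells in turn, lowering weights until the weight at each cell is at most $1+\zeta$.
This loses at most $4\zeta s$.
Dividing by $1+\zeta$ gives a fractional matching of total weight at least $(\E f-6\zeta)s$.
By Theorem~\ref{thm:kahn},
\[
\nu(H)\ge(\E f-7\zeta)s\ge\ell+t,\qquad\text{where }t\coloneqq\lceil\gamma s\rceil.
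\]

Remove $\ell+t$ disjoint edges.
There remain $p\coloneqq c-t\ge\eps s/2$ cells in each of $V_1,\ldots,V_d$, and $2p+t$ cells in $V_0$.
Form at random $p$ disjoint sets $C_1,\ldots,C_p$, each with one cell from each of $V_1,\ldots,V_d$ and two from $V_0$.
Let $Z$ be the set of the $t$ unused elements of $V_0$.
A positive proportion of every part was left after the removal.
Hence the expected number of missing sets $C_a$ is $O(sY_1)=O(1)$, and the expected number of missing sets $C_a\cup\{v\}$ with $v\in Z$ is $O(s^2Y_2)=O(1)$.

Choose an outcome in which both numbers are $O(1)$.
Since $t\to\infty$, we can add distinct elements of $Z$ to the missing sets $C_a$ so that they become members of $\F$.
This gives a short $s$-matching, a contradiction.

By linear programming duality, there is $w'\colon[n]\to[0,\infty)$ with
\[
\frac mn\,w'([n])+K\,\E\bigl[\one_{A\in\F}\,(1-w'(A))_+\bigr]\le\lambda+3\gamma\le1.
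\]
Thus $\Prob(A\in\F,\ w'(A)<1-\gamma)\le\gamma$.
Put $w=\min\{1,w'/(1-\gamma)\}$.
Then $\Prob(A\in\F,\ w(A)<1)\le\gamma$ and $w([n])\le(\lambda+O(\gamma))s$.
The claim follows on letting $\gamma$ tend to $0$ sufficiently slowly.
\end{proof}

From now on, put $\eta\coloneqq\eps/20$.

\begin{claim}\label{cl:stability}
After passing to a subsequence, there is $L_0\subseteq[n]$ with $\ell-o(s)\le|L_0|\le\ell-1$ such that each $v\in L_0$ lies in at most $\eta\binom n{m-1}$ missing $m$-sets, and $\Prob(A\in\F,\ A\cap L_0=\emptyset)=o(1)$.
\end{claim}

\begin{proof}
Take $w$ from Claim~\ref{cl:cover}.
Fix $\tau>0$, small in terms of $\eps$, and put $D=\{v:w(v)>1-\tau\}$.
Pass to a subsequence along which $|D|/s\to u$ and $w([n]\setminus D)/s\to\mu$.
Then
\begin{equation}\label{eq:budget}
(1-\tau)u+\mu\le\lambda.
\end{equation}
The event $A\cap D=\emptyset$ has probability $e^{-u}+o(1)$, and conditionally on it $w(A)$ has mean $\mu+o(1)$.
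Put $p=\Prob(A\notin\F,\ A\cap D\ne\emptyset)$.
By \eqref{eq:y} and Claim~\ref{cl:cover},
\begin{equation}\label{eq:missing}
e^{-u}\,\Prob(w(A)<1\mid A\cap D=\emptyset)+p\le e^{-\lambda}+o(1).
\end{equation}

Suppose that $\mu\ge\tau^{2/3}$.
Lemma~\ref{lem:tail} and \eqref{eq:missing} give
\[
-u-\mu+(1-\mu)\tau-C\tau^{4/3}\le-\lambda.
\]
Together with \eqref{eq:budget}, this yields $1-u-\mu\le C\tau^{1/3}$.
But $u+\mu\le\lambda/(1-\tau)\le1-\eps/2$, which is a contradiction for small $\tau$.

Hence $\mu<\tau^{2/3}$, and Markov's inequality gives
\[
\Prob(w(A)\ge1\mid A\cap D=\emptyset)\le\tau^{2/3}+o(1).
\]
Also $u\le\lambda+2\tau$ by \eqref{eq:budget}.
It now follows from \eqref{eq:missing} and Claim~\ref{cl:cover} that $|u-\lambda|$, $p$ and $\Prob(A\in\F,\ A\cap D=\emptyset)$ are all $O(\tau^{2/3})$, with an absolute implicit constant.
Letting $\tau\to0$ along a diagonal subsequence, we obtain sets $D$ with
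\[
|D|=\ell+o(s),\qquad p=o(1),\qquad\Prob(A\in\F,\ A\cap D=\emptyset)=o(1).
\]

Since $\E|A\cap D|^2=O(1)$, the Cauchy--Schwarz inequality gives
\[
\sum_{v\in D}\Prob(v\in A,\ A\notin\F)=\E\bigl[|A\cap D|\,\one_{A\notin\F}\bigr]=O(\sqrt p)=o(1).
\]
So only $o(s)$ elements of $D$ lie in more than $\eta\binom n{m-1}$ missing $m$-sets.
Delete them, and delete $o(s)$ further elements if necessary, to obtain $L_0$ with $|L_0|\le\ell-1$.
The set $A$ contains a deleted element with probability $o(1)$.
\end{proof}

Call $L\subseteq[n]$ \emph{admissible} if $|L|\le\ell-1$ and each $v\in L$ lies in at most $\eta\binom n{m-1}$ missing $m$-sets that have no other element in $L$.
The set $L_0$ is admissible.
Let $L\supseteq L_0$ be a maximal admissible set, and use the notation of Section~\ref{sec:setup} for this $L$.
Then $r=o(s)$ and $\rho_v\le3\eta\le\eps/4$ for all $v\in L$, so Lemma~\ref{lem:completion} applies.

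Let $f$ be the indicator of $\F$ on $\binom Rm$, and put $\alpha=\E f$.
Let $\xi M$ be the number of members of $\F$ whose type is low and different from $(0,m)$.
Then $|\F\setminus P_L|=(\alpha+\xi)M$.
We have $\alpha=o(1)$ by Claim~\ref{cl:stability}, and $\xi=O(1/s)$ by \eqref{eq:types}.

Extend $L$ to an $(\ell-1)$-set $L^*$.
Then $P_L\subseteq P_{L^*}$ and
\[
|P_{L^*}\setminus P_L|\ge M-\binom{|R|-r}m\ge M\Bigl(1-\Bigl(1-\frac r{|R|}\Bigr)^m\Bigr)=(1-o(1))\frac rsM.
\]
Since $|\F|\ge|P_{L^*}|$, \eqref{eq:loss} gives
\begin{equation}\label{eq:key}
\alpha+\xi\ge\frac\kappa2+(1-o(1))\frac rs.
\end{equation}
In particular, $\kappa=o(1)$.
Passing to a subsequence, we may assume that one of the following holds throughout:
\[
\text{Case I: }r\ge1,\qquad\qquad\text{Case II: }r=0.
\]

\subsection{Proof of Case I}

We show that this case is impossible.
First we check that the lower layers cannot account for the term $r/s$ in \eqref{eq:key}.

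\begin{claim}\label{cl:alpha}
We have $\alpha\ge(1-\eta/4)r/s$.
\end{claim}

\begin{proof}
Suppose that this fails along a subsequence.
Then \eqref{eq:key} gives $\xi\ge\eta r/(5s)$.
Since $\xi=O(1/s)$, we get $r=O(1)$.
By \eqref{eq:types}, $\F$ has $\Omega(M/s)$ members of type $(0,m-1)$ or $\Omega(M/s)$ members of type $(1,m-2)$.

In the first case, put $b=m-1$ and $S_1=\cdots=S_{r+1}=\emptyset$.
In the second case, put $b=m-2$.
The densities in $\binom Rb$ of the families $\{B:B\cup\{v\}\in\F\}$, for $v\in L$, then have sum $\Omega(s)$.
As $|L|\le s$, there are $\Omega(s)$ elements $v$ for which this density is $\Omega(1)$.
Let $S_1,\ldots,S_{r+1}$ be the singletons of $r+1$ of them.
In both cases there is a constant $\eta'>0$ such that each family
\[
\mathcal B_i=\Bigl\{B\in\binom Rb:S_i\cup B\in\F\Bigr\}
\]
has density at least $\eta'$, and $m+1-2|S_i|-b\ge1$.

Take $s$ random disjoint $b$-subsets of $R$.
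By Lemma~\ref{lem:variance}(i), with probability $1-o(1)$ each $\mathcal B_i$ contains at least $\eta's/2$ of them.
Choose distinct sets $A_1,\ldots,A_{r+1}$ from these $s$ at random.
Then
\[
\Prob(A_i\in\mathcal B_i\text{ for all }i)\ge(1-o(1))(\eta'/3)^{r+1}=\Omega(1).
\]
By Lemma~\ref{lem:completion}(ii), this probability is $O(\kappa)=o(1)$, a contradiction.
\end{proof}

Let $v\in R$.
Since $r\ge1$ and $L$ is maximal, $L\cup\{v\}$ violates the condition on missing sets.
The elements of $L$ still satisfy that condition, so $v$ lies in more than $\eta\binom n{m-1}$ missing $m$-subsets of $R$.
Therefore $f^{(1)}(v)\le1-\eta$ for every $v\in R$.

Put $\zeta=\eps\eta/4$ and $\theta=1-\eta/2$, and take a $d$-board with $d=d(\zeta,1)$.
For $Q\in V_i$ we have $\pi(Q)=\deg_f(Q)/|V_i|$.
Since $\theta\ge1-\eta+\zeta$ and $\theta z/s\ge\eps\ge\alpha+\zeta$, Lemma~\ref{lem:degree} with $\beta=1-\eta$ gives
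\[
\E\sum_Q\bigl(\pi(Q)-\theta/s\bigr)_+\le\frac{\zeta\alpha s}{2\eps s}=\frac{\eta\alpha}8.
\]
Whenever $\nu(H)\le r$, Lemma~\ref{lem:sparse} applies with $k=d+1$, $p=2\eps s$ and $t=\theta/s$, because $r=o(s)$.
As $\pi(H)=\bar f$, taking expectations yields
\[
\alpha\le\frac{\theta r}s+\frac{\eta\alpha}8+\E\bigl[\bar f\,\one_{\nu(H)>r}\bigr].
\]
By Claim~\ref{cl:alpha}, $\theta r/s\le(1-\eta/4)\alpha$.
So the last expectation is at least $\eta\alpha/8$.

The same claim gives $\alpha\ge1/(2s)$, and hence $\E\bar f^2=O(\alpha^2)$ by Lemma~\ref{lem:variance}(ii).
The Cauchy--Schwarz inequality now shows that
\[
\Prob(\nu(H)>r)\ge\frac{(\eta\alpha/8)^2}{\E\bar f^2}=\Omega(1).
\]
This contradicts Lemma~\ref{lem:completion}(i), since $\kappa=o(1)$.

\subsection{Proof of Case II}

Now $|L|=\ell-1$.
Take a $1$-board.
By the Cauchy--Schwarz inequality and Lemmas~\ref{lem:variance}(ii) and~\ref{lem:completion}(i),
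\[
\alpha^2\le\Prob(\nu(H)>0)\,\E\bar f^2=O(\kappa)\bigl(\alpha^2+\alpha/s\bigr).
\]
Since $\kappa=o(1)$, it follows that $\alpha=O(\kappa/s)$.

Next let $S\subseteq L$ and $0\le b\le m-2|S|$.
By Lemma~\ref{lem:completion}(ii) with $t=1$, the proportion of sets $B\in\binom Rb$ with $S\cup B\in\F$ is $O(\kappa)$, uniformly in $S$ and $b$.
Together with \eqref{eq:types}, this gives $\xi=O(\kappa/s)$.

Thus \eqref{eq:key} becomes $\kappa/2\le\alpha+\xi=O(\kappa/s)$.
Hence $\kappa=0$, and so $\alpha=\xi=0$.
This means that $\F\subseteq P_L$.
Since $|\F|\ge|P_L|$, we conclude that $\F=P_L$, contrary to the choice of $\F$.
This proves Theorem~\ref{thm:general}.\qed

\section{Proofs of the main results}\label{sec:deduce}

We may assume throughout that $\eps<1/2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:general} with $n=n_0$ and $\U=2^{[n]}$.
If $\nu(\F)<s$ and $|\F|\ge|P(m,s,\ell)|$, then $\F=P(m,s,\ell;L)$ for some $L$.
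This gives both the bound and the equality case.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:uniform}]
For (i), put $N_0=N_0(1/3)$, and note that $\lceil s/2\rceil\le2s/3$ for $s\ge3$.
Theorem~\ref{thm:main} covers all $m,s\ge N_0$.
The cases $m=1,2$ are proved in \cite{FK2017,KS2025}.
For each of the finitely many $3\le m<N_0$, Theorem~\ref{thm:CW} covers all large $s$, because $\frac{m+1}{2m+1}>\frac12$.
Let $s_0$ be the largest of these thresholds.

For (ii), use Theorem~\ref{thm:main} when $m\ge N_0(\eps)$, and Theorem~\ref{thm:CKSW} for the finitely many smaller $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:emc}]
Let $N_0$ be given by Theorem~\ref{thm:general} for $\eps'=\eps/(3+\eps)$, and take $t_0\ge\max\{N_0,6/\eps\}$.
The finitely many $k<N_0$ are covered by \cite{EG} and Theorem~\ref{thm:CSW}, after enlarging $t_0$.

Let $k\ge N_0$, and put $m=k$, $\ell=t$ and $s=\lfloor(n+t)/(k+1)\rfloor$.
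Then $n_0\le n\le n_0+m$ and
\[
s\ge\Bigl(1+\frac{\eps k}{k+1}\Bigr)t-1\ge\Bigl(1+\frac\eps3\Bigr)t.
\]
Thus $s\ge N_0$ and $\ell\le(1-\eps')s$.

Suppose that $\G\subseteq\binom{[n]}k$ satisfies $\nu(\G)<t$ and $|\G|\ge\binom nk-\binom{n-t+1}k$.
Put $\U=\binom{[n]}{\ge k}$ and $\F=\G\cup\binom{[n]}{\ge k+1}$.
A short $s$-matching in $\F$ would contain at least $t$ members of $\G$, so there is none.
Also $|\F|\ge|P_{[t-1]}|$.
By Theorem~\ref{thm:general}, $\F=P_L$ for some $(t-1)$-set $L$.
Hence $\G$ consists of all $k$-sets meeting $L$.
\end{proof}

\appendix

\section{The estimate in Lemma~\ref{lem:exp}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:exp}]
First let $Y$ be any convex combination of $E_1,\ldots,E_m$, and put $\varphi(t)=-\log\Prob(Y>t)$.
The density of $Y$ is a convolution of log-concave densities.
By Pr\'ekopa's theorem \cite{Prekopa}, both this density and $\Prob(Y>t)$ are log-concave, so $\varphi$ is convex.
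The variable $e^{-\varphi(Y)}$ is uniform on $(0,1)$, and Jensen's inequality gives $\varphi(1)\le\E\varphi(Y)=1$.
Since $\varphi(0)=0$, we obtain $\varphi(t)\le t$ on $[0,1]$.
In particular,
\begin{equation}\label{eq:small}
\Prob(Y\le t)\le t\qquad\text{for all }t\ge0.
\end{equation}

Now let $Y=\sum_ix_iE_i$ be as in the lemma, with $\tau\le1/4$.
Some set of coefficients has sum $a\in[\tau,1/2]$.
Indeed, if the largest coefficient is at least $1/2$, take all the others.
If it lies in $[\tau,1/2]$, take it alone.
Otherwise, add coefficients until their sum first reaches $\tau$.

Write $Y=(1-a)Y'+aY''$, where $Y'$ and $Y''$ are independent convex combinations of exponentials.
Apply \eqref{eq:small} to $Y'$, Jensen's inequality to $Y''$, and the bound $1-e^{-x}\ge x/(1+x)$.
For $t>0$ this gives
\[
\Prob(Y\le t)\le\frac{\E(t-aY'')_+}{1-a}\le\frac{\E(t-aE_1)_+}{1-a}=\frac{t-a(1-e^{-t/a})}{1-a}\le\frac{t^2}{(t+a)(1-a)}.
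\]
Take $t=\tau^{2/3}$.
The last denominator is concave in $a$, and for small $\tau$ its minimum on $[\tau,1/2]$ is attained at $a=\tau$.
Therefore
\[
\Prob(Y\le t)\le\frac{t^2}{(t+\tau)(1-\tau)}=t-\tau+O(\tau^{4/3}).
\]
Since $t^2=\tau^{4/3}$, also $\varphi(t)\le t-\tau+O(\tau^{4/3})$.
Finally, for $t\le\mu\le1$, convexity and $\varphi(1)\le1$ give
\[
\varphi(\mu)\le\frac{(1-\mu)\varphi(t)+\mu-t}{1-t}=\mu-\frac{(1-\mu)(t-\varphi(t))}{1-t}\le\mu-(1-\mu)\tau+O(\tau^{4/3}).
\]
All implicit constants are absolute, as required.
\end{proof}

\end{document}
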